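\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Long-range Bak--Sneppen avalanches]{Anomalous Avalanche Exponents of the
Long-Range Bak--Sneppen Model on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the avalanche exponents of an isotropic Bak--Sneppen model to first
order below its upper critical dimension. Each update refreshes the least fit
site, its nearest neighbours and, with probability $\lambda>0$, one more site at
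a random displacement with tail index $\alpha$. For $d\le3$ and small
$\eps=2-d/\alpha>0$, the exponents of the mean duration and of the critical
duration law are
\[
\gamma=1+\eps/3+o(\eps),\qquad \tau=3/2-\eps/6+o(\eps).
\]
The exponents are mean-field for $\alpha<d/2$, acquire explicit logarithmic
corrections at $\alpha=d/2<2$, and are not mean-field for $d/2<\alpha<2$.
Every $\lambda$ is allowed, and no spread-out assumption is made.

The proof has three parts. A two-sided estimate on long jumps identifies the
length scale of an avalanche. The same estimate shows that overlaps between
avalanches become rare when $\alpha\le d/2$. Finally, we derive a differential
equation for the density of a large avalanche.
\end{abstract}

\maketitle

\section{Introduction and main results}

In the Bak--Sneppen model \cite{BS}, the site of lowest fitness and its
neighbours are repeatedly given new independent fitnesses. The system is expected
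to organize itself at a threshold where its bursts of activity, or avalanches,
follow power laws with nontrivial exponents \cite{BS,PMB}. H\'enard \cite{H}
recently proved, for the nearest-neighbour model on $\Z^d$, that the threshold is
sharp and that the stationary fitnesses are asymptotically independent above it.
His argument does not give the power laws. For the one-sided model on $\Z$, he
obtained bounds on the critical tail in \cite{H1}.

The exponents have also resisted non-rigorous computation. Maslov \cite{Mas}
found exact equations for the avalanche hierarchy. From these and a scaling
ansatz, Marsili, De Los Rios and Maslov \cite{MDM} derived one relation between
the two independent exponents, and proposed as the next task an expansion in the
distance to the upper critical dimension. Simulations have placed that dimension
at eight \cite{DMV} and at four \cite{BP}. For spin systems, long-range
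interactions allow such an expansion on a fixed lattice \cite{FMN,Slade}. We
carry it out here, to first order, for a variant of the long-range Bak--Sneppen
models simulated in \cite{CDVV,GTC}.

Fix $d\ge1$, $\alpha>0$ and $\lambda\in(0,1]$. Let $Z$ have the law
\[
J(0)=1-\lambda,\qquad
J(z)=\lambda\,\frac{|z|^{-d-\alpha}}{\sum_{y\ne0}|y|^{-d-\alpha}}\quad(z\ne0).
\]
An update at $x$ gives independent $\operatorname{Exp}(1)$ fitnesses to the sites
of $x+\mathcal N$, where
\[
\mathcal N=\mathcal N_d\cup\{Z\},\qquad
\mathcal N_d=\{0,\pm e_1,\dots,\pm e_d\},
\]
and $Z$ is drawn afresh each time. Setting $\lambda=0$ would give the model of
\cite{H}. A \emph{$t$-avalanche} starts with all fitnesses above $t$ and a forced
update at the origin. It continues to update the least fit site until every
fitness exceeds $t$ again. Write $\xi(t)$ for the set of refreshed sites,
$\eta(t)$ for the number of updates, and
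\[
r(t)=|\xi(t)|,\qquad R(t)=\E r(t),\qquad D(t)=\E\eta(t),\qquad
t_c=\sup\{t:R(t)<\infty\}.
\]
Let $\gamma^\pm$, $\tau^\pm$ and $\tau_r^\pm$ be the upper and lower limits, as
$t\uparrow t_c$ or $n\to\infty$, of
\[
-\frac{\log D(t)}{\log(t_c-t)},\qquad
1-\frac{\log\PP(\eta(t_c)>n)}{\log n},\qquad
1-\frac{\log\PP(r(t_c)>n)}{\log n}.
\]
The mean-field values are $1$, $3/2$ and $3/2$. Throughout,
\[
\eps:=2-d/\alpha .
\]

\begin{theorem}[Anomalous exponents]\label{thm:main}
Let $d\in\{1,2,3\}$ and $\lambda\in(0,1]$. As $\eps\downarrow0$,
\[
\gamma^\pm=1+\frac\eps3+o(\eps),\qquad
\tau^\pm=\frac32-\frac\eps6+o(\eps),\qquad
\tau_r^\pm=\frac32-\frac\eps{12}+o(\eps).
\]
Moreover, for each sufficiently small $\eps>0$, put $\ell=D(t)^{1/\alpha}$. As
$t\uparrow t_c$, the probability measures $\PP(\,\cdot\in\xi(t))/R(t)$, rescaled
by $\ell$, are tight and have absolutely continuous limit points, and
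\begin{equation}\label{eq:hyper}
\E r(t)^2/\E r(t)\asymp\ell^d .
\end{equation}
\end{theorem}

Thus large avalanches have linear size $\ell$ and fill a positive fraction of the
corresponding volume. The second theorem locates the upper critical dimension.

\begin{theorem}[Upper critical dimension]\label{thm:dc}
Let $d\ge1$ and $\lambda\in(0,1]$.
\begin{enumerate}
\item[(i)] If $\alpha<d/2$, then $D(t)\asymp(t_c-t)^{-1}$ and
\[
\PP(\eta(t_c)>n)\asymp\PP(r(t_c)>n)\asymp n^{-1/2}.
\]
\item[(ii)] If $\alpha=d/2<2$, then
$D(t)=(t_c-t)^{-1}|\log(t_c-t)|^{1/3+o(1)}$ and
\[
\PP(\eta(t_c)>n)=\frac{(\log n)^{1/3+o(1)}}{\sqrt n},\qquad
\PP(r(t_c)>n)=\frac{(\log n)^{1/6+o(1)}}{\sqrt n}.
\]
\item[(iii)] If $d/2<\alpha<2$, then $\gamma^-\ge1+(2\alpha-d)/(5d+\alpha)$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $d\ge5$, part (i) allows $\alpha>2$. An arbitrarily rare perturbation of the
nearest-neighbour rule, with finite variance, therefore has mean-field exponents.
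\end{remark}

\begin{remark}
The relation predicted in \cite{MDM} reads $\tau=3/2-(1-m)+O((1-m)^2)$, where the
range of an avalanche scales as the $m$-th power of its duration. The value of
$m$ is left undetermined there. Theorem~\ref{thm:main} gives
$(\tau^\pm-1)/(\tau_r^\pm-1)=1-\eps/6+o(\eps)$ for this power, in agreement with
that relation.
\end{remark}

\begin{remark}
We do not prove that the upper and lower exponents coincide when $\eps>0$, only
that they have the same first-order expansion. Our arguments need $\lambda>0$,
and the admissible range of $\eps$ depends on $\lambda$. They do not determine
the exponents of the pure nearest-neighbour model.
\end{remark}

\subsection{Proof strategy}
We use $\sigma=\log D(t)$ as a clock and follow two quantities. One is the
probability $\delta$ that a typical site of a grafted avalanche has already been
visited. The other is the density $g=\E r^2/(R\,\ell^d)$, which serves as a
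coupling constant.

\medskip\noindent
\textbf{1. Long jumps fix the length scale.}
An avalanche makes $D$ updates on average, and each may start a distant avalanche
of mean size comparable to $R$. We turn this count into a pointwise upper bound,
with an error that is small in total mass. This identifies $D^{1/\alpha}$ as the
length scale, although repeated visits make $D$ much larger than $R$.

\medskip\noindent
\textbf{2. Overlaps weaken themselves.}
The ratio $K=D/R$ satisfies $(\log K)^{\boldsymbol\cdot}=\delta$, and a tree
bound gives $g\lesssim D^\eps/K$. Suppose $\eps\le0$. Either $\delta$ is
integrable, or $K$ diverges and $g$ tends to zero. In both cases $\delta\to0$.
This replaces the usual assumption of weak initial coupling.

\medskip\noindent
\textbf{3. The flow of the density.}
When $\delta$ is small, we identify the correlation functions that measure the
loss due to overlaps. The result is
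\[
\delta=(I_3+o(1))\,g,\qquad
(\log g)^{\boldsymbol\cdot}=\eps-(3+o(1))\,\delta ,
\]
with a constant $I_3>0$. For small $\eps>0$ this traps $\delta$ near $\eps/3$,
and the exponents follow.

\subsection{Methodological perspective}
The avalanche hierarchy and the use of Burgers characteristics are taken from
\cite{Mas,H}. Cutting off long jumps and studying differential equations for
volume moments is inspired by Hutchcroft's non-perturbative work on long-range
percolation \cite{HuI,HuIII}. The bound \eqref{eq:tree} is an analogue of the
tree-graph inequality \cite{AN}, and \eqref{eq:U} resembles the Simon--Lieb
inequality \cite{Simon,Lieb}. Lemma~\ref{lem:entropy} is a change-of-measure
argument in the spirit of \cite{CCFS}. The form of Theorem~\ref{thm:main} is
comparable to Slade's theorem for weakly coupled $O(n)$ models \cite{Slade},
whose proof is quite different.

\subsection{Organization of the paper}
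Section~\ref{sec:basic} contains the evolution equations and the general
inequalities. Section~\ref{sec:jumps} treats long jumps. Section~\ref{sec:flow}
derives the flow of $g$, and Section~\ref{sec:exponents} deduces the theorems.

\section{Avalanche hierarchy and basic identities}\label{sec:basic}

We use three results of \cite{H}.
\begin{enumerate}
\item[(H1)] \cite[Proposition~2.1]{H}. As the level increases from
$\xi(0)=\mathcal N$, each site $x$ of the current range $A$ receives marks at
rate one. A mark at level $u$ carries an independent $u$-avalanche, with range
$B$. It replaces $A$ by $A\cup(x+B)$ and adds the duration of that avalanche.
This description is valid below $t_c$, and at all levels if it is stopped when
the range reaches a given finite size.
\item[(H2)] \cite[Lemma~2.2, Proposition~5.1]{H}. For $t<t_c$, all moments of
$r(t)$ are finite and $D(t)=\exp\int_0^tR$.
\item[(H3)] \cite[Lemma~3.2]{H}. If $0\in B$ and $|B|\ge|A|\ge3$, then
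$\sum_{x\in A}|(x+B)\setminus A|\ge|A||B|/5$.
\end{enumerate}
Statement (H3) is deterministic. The proofs of (H1) and (H2) need only that
successive refreshed sets are independent, of bounded size, and contain the
updated site. They apply here with $2d+2$ in place of $2d+1$.

By (H1) and (H3), $R^2/10\le R'\le R^2$. The inequality
$\partial_t\E[r\wedge n]\le(\E[r\wedge n])^2$ holds at every level, so $R$ stays
finite before $t+1/R(t)$. Consequently,
\begin{equation}\label{eq:R}
1\le(t_c-t)R(t)\le10 .
\end{equation}
Hence $\sigma=\log D(t)$ runs through $[0,\infty)$. We regard all quantities as
functions of either $t$ or $\sigma$, and a dot denotes
$d/d\sigma=R^{-1}d/dt$. Put
\[
M_j=\E r^j,\quad m_j=\frac{M_j}R,\quad N=m_2,\quad K=\frac DR,\quad
\ell=D^{1/\alpha},\quad g=\frac N{\ell^d},\quad \beta=\frac{\dot M_2}{M_2}.
\]
Let $G(y)=\PP(y\in\xi)$ and $p_A(y)=|\{x\in A:x+y\in A\}|$. Define the even
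functions
\[
\mu=\frac GR,\qquad P=\frac{\E p_\xi}{M_2},\qquad
Q(y)=\frac{\E[r\1_{y\in\xi}]}{M_2},\qquad P^+=\frac{\E[r\,p_\xi]}{RN^2}.
\]
The first three have mass one, and $P^+$ has mass $m_3/N^2$. Norms and the
pairing $\langle\cdot,\cdot\rangle$ refer to counting measure on $\Z^d$, and
$p'=p/(p-1)$.

Let $A,B$ be independent copies of $\xi(t)$, of sizes $X,Y$, and put
$o_x=|(x+B)\cap A|$. Set
\[
\delta=R^{-2}\,\E\sum_{x\in A}o_x=N\langle P,\mu\rangle,\qquad
\Omega=\frac1{R^2N}\,\E\sum_{x\in A}o_x^2 .
\]
If $(A,x)$ and $(B,b)$ are sampled independently from the \emph{size-biased law}
$\PP(dA)\1_{x\in A}/R$, then $\delta$ is the probability that $x+b\in A$. Under
this law $X^{j-1}$ has mean $m_j$.

\begin{lemma}[Evolution equations]\label{lem:evol}
We have $\dot R/R=1-\delta\in[1/10,1]$, $\dot K/K=\delta$, and
\begin{gather}
3-\beta=2N\langle P^+,\mu\rangle+2N\langle P,Q\rangle-\Omega
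\in\bigl[0,\,4\sqrt{\delta m_3}/N\bigr],\label{eq:beta}\\
\dot m_j\le(j+\delta)m_j+C_j\sum_{i=2}^{j-1}m_im_{j+1-i}.\label{eq:mom}
\end{gather}
Moreover,
\begin{equation}\label{eq:evol}
\begin{aligned}
\dot\mu&=\mu*\mu-(1-\delta)\mu-E_0,\\
\dot P&=2\mu*P+(1-\beta)P-E_1,\\
\dot Q&=2\mu*Q+(1-\beta)Q-E_2,\\
\dot P^+&=2\mu*P^++P+2P*Q+(3-2\beta-\delta)P^+-E_3,
\end{aligned}
\end{equation}
where the $E_i$ are nonnegative, $\|E_0\|_1=\delta$,
$\|E_1\|_1=\|E_2\|_1=3-\beta$, and $\|E_3\|_1\le12\,\delta^{1/3}m_4^{2/3}/N^2$.
\end{lemma}

\begin{proof}
We apply compensation, which (H2) justifies for polynomial observables. A graft
at $x$ changes the size from $X$ to $X+Y-o_x$. This gives the formula for
$\dot R$, the inequality \eqref{eq:mom}, and
\[
M_2'=3RM_2-\E\sum_{x\in A}\bigl(2(X+Y)o_x-o_x^2\bigr),
\]
which is the identity in \eqref{eq:beta}. The bound there is Cauchy--Schwarz
under the size-biased law.

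For \eqref{eq:evol}, replace the union by the sum $\1_A+\1_{x+B}$. Each
observable can only increase, and its expected increment factorizes. For example,
the increment of $Xp_A$ becomes
\[
Yp_A+(X+Y)p_B+(X+Y)\sum_{z\in A}
\bigl(\1_{z+\cdot\,\in x+B}+\1_{z-\cdot\,\in x+B}\bigr).
\]
After summation over $x\in A$, its mean is
$R^2N^2(2P^++P+2\mu*P^++2P*Q)$. Normalizing gives the last equation, and the
others are simpler. The masses of $E_0,E_1,E_2$ are determined by
$\|\mu\|_1=\|P\|_1=\|Q\|_1=1$. For $E_3$, use
$(X+Y)^3-(X+Y-o_x)^3\le3(X+Y)^2o_x$ and H\"older's inequality.
\end{proof}

For $s\le t<t_c$, place the marks of (H1) independently at all sites. Let
$\Phi_{s,t}(A)$ be the set obtained from $A$ by applying the marks with levels in
$(s,t]$. Then $\Phi_{s,t}(A)=\bigcup_{x\in A}\Phi_{s,t}(\{x\})$. Put
\begin{gather*}
S_{s,t}(y)=\{x:y\in\Phi_{s,t}(\{x\})\},\qquad
w_{s,t}(y)=\PP\bigl(y\in\Phi_{s,t}(\{0\})\bigr),\\
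h^y_s(A)=\PP\bigl(S_{s,t}(y)\cap A\ne\varnothing\bigr),\qquad
T_t(y,y')=\PP(y,y'\in\xi(t)).
\end{gather*}
Let $\Gamma_{s,t}$ be the convolution exponential of $\int_s^tG_u\,du$. Its mass
is $D(t)/D(s)$.

\begin{lemma}[Point flows and the tree bound]\label{lem:tree}
We have
\begin{gather}
w_{s,t}=e^{-(t-s)}\1_{\{0\}}+(1-e^{-(t-s)})G_t\le G_t,\label{eq:w}\\
\sum_{y,z}\PP\bigl(0,z\in S_{s,t}(y)\bigr)\le2\bigl(D(t)/D(s)\bigr)^2,
\label{eq:S}\\
T_t(y,y')\le\sum_{z,x,x'}\Gamma_{s,t}(z)\,T_s(x,x')\,
w_{s,t}(y-z-x)\,w_{s,t}(y'-z-x').\label{eq:tree}
\end{gather}
In particular, $N\lesssim RD$ and $g\lesssim D^\eps/K$.
\end{lemma}

\begin{proof}
The first mark at the origin, at a level $u$, turns $\{0\}$ into a copy of
$\xi(u)$, which then evolves into a copy of $\xi(t)$. This proves \eqref{eq:w}.

As $s$ decreases, $S=S_{s,t}(0)$ gains one site at a time, at total rate at most
$|S|R(s)$. So $|S|$ is dominated by a Yule process, whose value is geometric with
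mean $D(t)/D(s)$. By translation invariance the left side of \eqref{eq:S} is
$\E|S|^2$.

The process $h^y_u(\xi(u))$ is a martingale ending at $\1_{y\in\xi(t)}$. Its jump
at a graft $x+B$ lies between $0$ and $h^{y-x}_u(B)$. Hence
$F_u(y,y')=\E[h_u^y(\xi(u))h_u^{y'}(\xi(u))]$ satisfies
\[
\partial_uF_u(y,y')\le\sum_xG_u(x)F_u(y-x,y'-x).
\]
Since $F_t=T_t$ and $h_s^y(A)\le\sum_{x\in A}w_{s,t}(y-x)$, Gronwall's inequality
gives \eqref{eq:tree}. Summing it with $s=0$ gives $M_2\lesssim DR^2$.
\end{proof}

\begin{lemma}[Lower bound on the second moment]\label{lem:entropy}
For $\sigma\ge2$, we have $M_2\gtrsim R^4/D$.
\end{lemma}

\begin{proof}
Let $t<t'$ correspond to $\sigma-1$ and $\sigma$, and write $t'=(1+h)t$. Then
$h\lesssim1/R(t)$ and $R(t')-R(t)\gtrsim R(t)$. A $t$-avalanche run with
exponential fitnesses of rate $1+h$ has the law of a $t'$-avalanche. It draws at
most $2d+2$ fitnesses per update. By Wald's identity, the relative entropy of the
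rate-one exploration with respect to this one is $O(h^2D(t))$. Relative entropy
dominates the squared Hellinger distance, so Cauchy--Schwarz gives
$(R(t')-R(t))^2\lesssim M_2(t')\,h^2D(t)$. The claim follows.
\end{proof}

\begin{lemma}[Continuity in $\alpha$]\label{lem:cont}
The functions $t,g,\delta,\beta$ of $\sigma$ depend continuously on $\alpha$,
uniformly on bounded intervals.
\end{lemma}

\begin{proof}
Let $\alpha\to\alpha_0$ and fix $t<t_c(\alpha_0)$. The law of $Z$ converges in
total variation and the avalanche has finite duration. The two range processes
can therefore be coupled to agree on $[0,t]$ with probability tending to one. By
\eqref{eq:mom}, all moments are bounded uniformly in $\alpha$ as long as
$\log D_\alpha\le\log D_{\alpha_0}(t)+1$. Expectations of polynomial observables
thus converge uniformly up to that level. The convergence of $R$ shows that this
level is not reached before $t$.
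\end{proof}

\section{Long jumps}\label{sec:jumps}

In this section $\eps\le1/20$. Below $t_c$, an avalanche is a finite tree of
nested grafts. For $1\le\rho\le\infty$, define $\xi^\rho(t)\subseteq\xi(t)$ by
induction on the duration. Start from $\mathcal N$, leaving out $Z$ if
$|Z|>\rho$. Keep a graft if its root belongs to the current truncated range, and
then add its own truncated range. The process $\xi^\rho$ evolves as in (H1), with
its own law as graft law. A superscript $\rho$ refers to this process. In
particular, $D^\rho=\exp\int R^\rho$ and $(R^\rho)'\le(R^\rho)^2$.

Write $J^{\rho,\rho'}(z)=J(z)\1_{\rho<|z|\le\rho'}$, and put
\[
q=D\,\|J^{\rho,\infty}\|_1\asymp(\ell/\rho)^\alpha,\qquad
\bar g(\sigma)=e^{-\sigma/20}+\int_0^\sigma
g(\sigma')e^{-(\sigma-\sigma')/20}\,d\sigma' .
\]

\begin{proposition}[Long-jump decomposition]\label{prop:jump}
For $1\le\rho<\rho'\le\infty$,
\begin{equation}\label{eq:U}
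0\le G^{\rho'}_t-G^\rho_t\le
\Gamma^\rho_{0,t}*J^{\rho,\rho'}*w^{\rho'}_{0,t}.
\end{equation}
For $\rho'=\infty$, the difference $\mathcal E$ between the last two expressions
satisfies
\begin{equation}\label{eq:L}
\|\mathcal E\|_1\le CR\,\bar g\,(\ell/\rho)^{d+\alpha}.
\end{equation}
\end{proposition}

\begin{proof}
Define $h^y_u$ and $S=S_{u,t}(y)$ using the $\rho'$-process, and let
\[
F_u(y)=\E\bigl[h^y_u(\xi^{\rho'}(u))-h^y_u(\xi^\rho(u))\bigr].
\]
Then $F_t=G_t^{\rho'}-G_t^\rho$. The first term of $F_u$ does not depend on $u$.
Apply compensation to the second, together with the backward equation for $h$.
This gives
\[
\partial_uF_u(y)=\E\sum_{x\in\xi^\rho(u)}
\1\bigl\{S\text{ meets }x+B^{\rho'},\text{ but neither }x+B^\rho
\text{ nor }\xi^\rho(u)\bigr\},
\]
where $S$, $\xi^\rho(u)$ and the graft $(B^\rho,B^{\rho'})$ are independent.
Dropping the restriction that $S$ misses $\xi^\rho(u)$ turns the right side into
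$G_u^\rho*F_u(y)$. Likewise,
\[
F_0(y)=\sum_zJ^{\rho,\rho'}(z)\,
\PP\bigl(z\in S,\ S\cap\mathcal N_d=\varnothing\bigr)
\le J^{\rho,\rho'}*w^{\rho'}_{0,t}(y).
\]
Integrating proves \eqref{eq:U}.

Now take $\rho'=\infty$. By \eqref{eq:U},
$\|G_u-G^\rho_u\|_\infty\le CD(u)R(u)\rho^{-d-\alpha}$. The term dropped at level
$u$ is at most
\[
\sum_{x,a,b}T_u(x,a)\,(G_u-G_u^\rho)(b)\,\PP(a,\,x+b\in S).
\]
By \eqref{eq:S}, its sum over $y$ is at most
$CM_2(u)D(u)R(u)\rho^{-d-\alpha}(D(t)/D(u))^2$. Similarly, the term dropped at
level zero has mass at most $C\rho^{-d-\alpha}D(t)^2$. Propagation from $u$ to
$t$ multiplies masses by at most $D(t)/D(u)$. Therefore
\[
\|\mathcal E\|_1\le C\rho^{-d-\alpha}D^3
\Bigl(1+\int_0^\sigma M_2(\sigma')e^{-2\sigma'}d\sigma'\Bigr).
\]
Substitute $D^3=\ell^{d+\alpha}D^\eps$ and $M_2=RgD^{2-\eps}$. Since
$R(\sigma')\le R(\sigma)e^{-(\sigma-\sigma')/10}$, we obtain \eqref{eq:L}.
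\end{proof}

Summing over sites and using \eqref{eq:w} gives
\begin{equation}\label{eq:mass}
(1-e^{-t})D^\rho\|J^{\rho,\infty}\|_1-C\bar g(\ell/\rho)^{d+\alpha}
\le1-\frac{R^\rho}R\le q,\qquad D^\rho\ge e^{-q}D .
\end{equation}
The last inequality follows by integrating the preceding one in $\sigma$.

We next introduce a bootstrap condition. Given $g_0\ge1$ and $\sigma_*\ge1$, say
that $\mathrm W(\sigma)$ holds if $d\le3$, $d/2\le\alpha\le d/2+1/100$, and
\[
g\le g_0\ \text{ on }[0,\sigma],\qquad
\delta\le\delta_0\ \text{ and }\ \beta\ge2.9\ \text{ on }[\sigma_*,\sigma].
\]
Here $\delta_0\le1/10$ depends only on $d,\lambda,g_0$, and is chosen in the next
proof. Under $\mathrm W(\sigma)$, constants depend only on
$d,\lambda,g_0,\sigma_*$. Note that $t$ is bounded below, uniformly in $\alpha$,
when $\sigma\ge1$.

\begin{lemma}[Anticoncentration]\label{lem:Lp}
The bound $\|\mu\|_p\lesssim\ell^{-d/p'}$ holds
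\begin{enumerate}
\item[(a)] with $p'=20d/\alpha$, if $\alpha\le d/2$ and $g\to0$;
\item[(b)] with $p=3/2$, under $\mathrm W(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $t_\rho$ by $\ell(t_\rho)=\rho$. We claim that for large $\rho$, at all
levels under consideration,
\begin{equation}\label{eq:frozen}
D^\rho\lesssim\rho^\alpha,\qquad R^\rho\lesssim R(t_\rho).
\end{equation}

In case (a), let $t_1$ be the level at which $q=1/2$. Let $t_2\le t_c$ be the
first later level at which $R\ge20R^\rho$. On $[t_1,t_2)$ we have
$D/D(t_1)\le(D^\rho/D^\rho(t_1))^{20}$, and $D^\rho(t_1)\asymp\rho^\alpha$.
Thus $\ell\lesssim\rho$ as long as
$\Xi:=(1-e^{-t})D^\rho\|J^{\rho,\infty}\|_1\le2$. But then \eqref{eq:mass} gives
$\Xi\le1+C\bar g\le3/2$ for large $\rho$. By continuity, $\ell\lesssim\rho$
throughout $[t_1,t_2)$, and so $t_2<t_c$. By \eqref{eq:R},
$t_c-t_2\le1/(2R^\rho(t_2))$. Hence $R^\rho\le2R^\rho(t_2)$ and
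$D^\rho\le eD^\rho(t_2)$ up to $t_c$, which proves \eqref{eq:frozen}.

In case (b), let $t_1$ be the level at which $q$ equals a small constant
depending on $g_0$. Then \eqref{eq:mass} gives $R^\rho(t_1)\le(1-c)R(t_1)$, with
$c>0$ depending only on $d,\lambda,g_0$. Take $\delta_0\le c/20$, and take $\rho$
so large that $\sigma(t_1)\ge\sigma_*$. Since $(1/R^\rho-1/R)'\ge-\delta$, at
later levels we have
\[
\frac1{R^\rho}\ge\frac c{R(t_1)}-\delta_0(t_c-t_1)\ge\frac c{2R(t_1)}.
\]
Together with \eqref{eq:R}, this proves \eqref{eq:frozen} again.

By \eqref{eq:U} and \eqref{eq:frozen}, the function $G^{2\rho}-G^\rho$ has mass
$O(R(t_\rho))$ and supremum $O(R(t_\rho)\rho^{-d})$. Its $p$-norm is therefore
$O(R(t_\rho)\rho^{-d/p'})$. The same holds for $G-G^\rho$ when
$\ell/2<\rho\le\ell$. For a fixed large cutoff, $\|G^\rho\|_p\le R^\rho=O(1)$.
Finally, $R(t_\rho)\lesssim R\,(\rho/\ell)^{\kappa\alpha}$ for $\rho\le\ell$,
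with $\kappa=1/10$ in case (a) and $\kappa=9/10$ in case (b). In both cases
$\kappa\alpha>d/p'$. The sum over dyadic $\rho\le\ell$ is thus
$O(R\ell^{-d/p'})$.
\end{proof}

Let $\chi_k(y)=1-\cos(k\cdot y)$, so that $\langle\chi_k,\mu\rangle=1-\hat\mu(k)$.
For even probability measures,
\begin{equation}\label{eq:chi}
\langle\chi_k,f*f'\rangle\le\langle\chi_k,f\rangle+\langle\chi_k,f'\rangle .
\end{equation}
A Riemann sum approximation gives $1-\hat J(k)\sim b_\alpha|k|^\alpha$ as
$k\to0$, locally uniformly in $\alpha\in(0,2)$, with $b_\alpha>0$ continuous.
Let $b$ be the value of $(1-e^{-t_c})b_\alpha$ at $\alpha=d/2$.

\begin{lemma}[Small frequencies]\label{lem:fourier}
Under $\mathrm W(\sigma)$, we have $1-\hat\mu(k)\lesssim|\ell k|^\alpha$.
Moreover, $(1-\hat\mu(k))/|\ell k|^\alpha\to b$ as $\ell k\to0$,
$\sigma\to\infty$ and $\alpha\to d/2$ jointly.
\end{lemma}

\begin{proof}
Put $V^\rho=\sum_y|y|^2G^\rho(y)/R$, and choose $\Lambda\ge1$ so that $q\le1/2$
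whenever $\rho\ge\Lambda\ell$. We first show that
\begin{equation}\label{eq:V}
V^\rho\le C_1\ell^\alpha\rho^{2-\alpha}\qquad(\rho\ge\Lambda\ell).
\end{equation}
Use $\partial_tG^\rho\le G^\rho*G^\rho$ and \eqref{eq:chi}, and let $k\to0$. This
shows that $\log V^\rho$ grows at rate at most $1+\delta$ in $\sigma$. Since
$V^\rho(0)\lesssim\rho^{2-\alpha}$, the bound holds for $\sigma\le\sigma_*+L$,
for any fixed $L$, if $C_1$ is large.

Suppose that it holds up to $\sigma'=\sigma-L\ge\sigma_*$, and put
$\rho_0=\Lambda\ell(\sigma')\le e^{-L/\alpha}\rho$. The probability measure
$\Gamma^{\rho_0}_{0,t}/D^{\rho_0}$ at time $\sigma'$ has second moment
$\int_0^{\sigma'}V^{\rho_0}$. Taking second moments in \eqref{eq:U} at that time
gives
\[
V^\rho\le V^{\rho_0}+\tfrac12V^\rho+\tfrac12\int_0^{\sigma'}V^{\rho_0}
+Ce^{\sigma'}\rho^{2-\alpha}.
\]
Hence $V^\rho(\sigma')\le e^{\sigma'}(3C_1\rho_0^{2-\alpha}+C\rho^{2-\alpha})$,
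and
\[
V^\rho(\sigma)\le\ell^\alpha\rho^{2-\alpha}\,e^{\delta_0L}
\bigl(3C_1e^{-L(2-\alpha)/\alpha}+C\bigr).
\]
As $\delta_0<(2-\alpha)/\alpha$, choosing first $L$ and then $C_1$ large closes
the induction.

Now let $v=|\ell k|$ be small and take $\rho=\ell v^{-1/2}$, so that
$q\asymp v^{\alpha/2}$. Pair
\[
G=G^\rho+\Gamma^\rho_{0,t}*J^{\rho,\infty}*w_{0,t}-\mathcal E
\]
with $\chi_k/R$. By \eqref{eq:V} and \eqref{eq:L}, the first and last terms
contribute $O(v^{\alpha+1-\alpha/2})$ and $O(v^{\alpha+(d-\alpha)/2})$. Both are
$o(v^\alpha)$. The middle term contributes
\[
\frac{\|w_{0,t}\|_1}R\,D^\rho\langle\chi_k,J^{\rho,\infty}\rangle
+O\bigl(q\,(v^\alpha+1-\hat\mu(k))\bigr),
\]
where the error accounts for the Fourier transforms of $\Gamma^\rho$ and $w$.
Here
\[
D^\rho=(1+O(q))D,\qquad
D\langle\chi_k,J^{\rho,\infty}\rangle=D(1-\hat J(k))+o(v^\alpha),
\]
and $\|w_{0,t}\|_1/R=1-e^{-t}+O(1/R)$. This proves the upper bound, which is
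trivial when $v$ is not small. Finally, $t_c-t\lesssim e^{-\sigma/10}$ uniformly
in $\alpha$. By Lemma~\ref{lem:cont}, $t\to t_c(d/2)$ in the stated limit, and
the second assertion follows.
\end{proof}

\section{The flow of the density}\label{sec:flow}

\begin{proposition}[Overlaps vanish]\label{prop:entry}
Let $\alpha\le d/2$. Then $g$ is bounded, $\delta\to0$, $m_j\lesssim N^{j-1}$ for
$j=3,4$, and $3-\beta\lesssim\sqrt\delta$. If $\alpha<d/2$, then $\delta$ decays
exponentially in $\sigma$.
\end{proposition}

\begin{proof}
Recall that $g\lesssim D^\eps/K$ and that $K$ is nondecreasing. If $\eps<0$ or
$K\to\infty$, then $g\to0$. In that case Lemma~\ref{lem:Lp}(a) and the
inequalities of H\"older and Jensen give
\[
\delta=R^{-1}\E\sum_{x\in A}\mu(A-x)\le\|\mu\|_pN^{1/p'}\lesssim g^{1/p'}.
\]
This tends to zero, and does so exponentially if $\eps<0$. If $K$ is bounded,
then $\delta$ is integrable. The quantity $\delta R^2=\langle\E p_\xi,G\rangle$
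is nondecreasing, so $\delta(\sigma+s)\ge e^{-2s}\delta(\sigma)$ for $s\ge0$.
Again $\delta\to0$.

Let $N^*(\sigma)=\max_{\sigma'\le\sigma}N(\sigma')e^{1.8(\sigma-\sigma')}$. For
$j=3,4$, we eventually have $j+\delta\le j+1/2<1.8(j-1)$. Thus \eqref{eq:mom}
gives $m_j\lesssim(N^*)^{j-1}$. By Lemma~\ref{lem:entropy},
$N\gtrsim D^2/K^3=e^{(2-o(1))\sigma}$. Hence $N=N^*$ at arbitrarily late times.
At any sufficiently late such time, \eqref{eq:beta} gives
$\dot N/N=\beta-1+\delta>1.8$, so the equality $N=N^*$ persists. The remaining
claims follow.
\end{proof}

For the rest of this section let $d\le3$. By Proposition~\ref{prop:entry}, we can
fix $g_0$, then $\delta_0$, then $\sigma_*$, so that at $\alpha=d/2$ the
condition $\mathrm W(\sigma)$ holds for every $\sigma$, with strict inequalities.
Put
\[
\varphi(k)=\frac1{1+b|k|^{d/2}},\qquad
I_j=\int_{\mathbb R^d}\varphi(k)^j\frac{dk}{(2\pi)^d}.
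\]
In polar coordinates, $I_j$ is proportional to
$\int_0^\infty x(1+x)^{-j}dx$. Hence
\begin{equation}\label{eq:ratio}
I_4=I_3/3 .
\end{equation}

\begin{proposition}[First-order overlap]\label{prop:loop}
For each $\kappa>0$ there are $L,\delta_1>0$ with the following property. Suppose
that $\mathrm W(\sigma)$ holds, $\sigma\ge\sigma_*+L$, $\alpha\le d/2+\delta_1$,
and $\delta\le\delta_1$ on $[\sigma-L,\sigma]$. Then, at time $\sigma$,
\[
|\delta-I_3g|\le\kappa I_3g,\qquad |3-\beta-4\delta|\le\kappa\delta .
\]
\end{proposition}

\begin{proof}
Take sequences $\alpha_n\to d/2$ and $\sigma_n\ge\sigma_*+n$ such that
$\mathrm W(\sigma_n)$ holds and $\delta\le1/n$ on $[\sigma_n-n,\sigma_n]$. It
suffices to show that $\delta/g\to I_3$ and $(3-\beta)/g\to4I_3$ at time
$\sigma_n$. Write $\ell_n=\ell(\sigma_n)$.

\smallskip
\emph{Step 1: uniform bounds.}
Since $\dot N\ge1.9N$ on $[\sigma_*,\sigma_n]$, the inequality \eqref{eq:mom}
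gives $m_j\lesssim N^{j-1}$ for $j=3,4$. Thus $\beta\to3$ and $\|E_i\|_1\to0$,
uniformly on $[\sigma_n-n,\sigma_n]$.

Let $x=\ell^{3d/4}\|P\|_4$. By Young's inequality and interpolation,
\[
\|\mu*P\|_4\le\|\mu\|_{3/2}\|P\|_{12/7}\le\|\mu\|_{3/2}\|P\|_4^{5/9}.
\]
The factor $\ell^{3d/4}$ grows at rate at most $3/2$. So \eqref{eq:evol} and
Lemma~\ref{lem:Lp}(b) give $\dot x\le-0.4x+Cx^{5/9}$ after $\sigma_*$, and $x$ is
bounded. The same argument applies to $Q$, and then to $P^+$:
\begin{equation}\label{eq:L4}
\|P\|_4+\|Q\|_4+\|P^+\|_4\lesssim\ell^{-3d/4}.
\end{equation}
By \eqref{eq:chi} and Lemma~\ref{lem:fourier}, $f=1-\hat P(k)$ satisfies
$\dot f\le(3-\beta)f+Ce^\sigma|k|^\alpha$, with $f(0)\lesssim|k|^\alpha$. The same
holds for $Q$. As $3-\beta\le0.1$ after $\sigma_*$, we obtain
\begin{equation}\label{eq:tight}
(1-\hat P(k))+(1-\hat Q(k))\lesssim|\ell k|^\alpha .
\end{equation}

\smallskip
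\emph{Step 2: Fourier limits.}
Fix $k\in\mathbb R^d$. Evaluate the transforms of $\mu,P,Q,P^+$ at frequency
$k/\ell_n$ and time $\sigma_n+s$, for $s\le0$. These functions of $s$ are bounded
and equicontinuous. By \eqref{eq:evol}, any subsequential limit
$(f_0,f_1,f_2,f_3)$ solves
\[
\dot f_0=f_0^2-f_0,\qquad \dot f_i=(2f_0-2)f_i\quad(i=1,2),\qquad
\dot f_3=(2f_0-3)f_3+f_1+2f_1f_2
\]
on $(-\infty,0]$. Lemma~\ref{lem:fourier} forces
$f_0=(1+b|k|^{d/2}e^s)^{-1}$. By \eqref{eq:tight}, $f_1$ and $f_2$ tend to one as
$s\to-\infty$, so $f_1=f_2=f_0^2$. Since $2f_0-3\le-1$, the last equation has a
unique bounded solution, and substitution shows that it is $f_0^2+2f_0^3$. At
time $\sigma_n$, the four rescaled transforms therefore converge to
\begin{equation}\label{eq:limits}
\varphi,\qquad\varphi^2,\qquad\varphi^2,\qquad\varphi^2+2\varphi^3 .
\end{equation}

\smallskip
\emph{Step 3: strong convergence.}
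For $z\in\Z^d$, write $\Delta(f)=\|f(\cdot+z)-f\|_1$. Take $\rho$ to be a large
constant multiple of $\ell$, and let
$\mu^\sharp=\Gamma^\rho_{0,t}*J^{\rho,\infty}*w_{0,t}/R$. Its mass is of order
$q$, while $\|\mathcal E\|_1/R=O(q^{1+d/\alpha})$. Hence
\[
\|\mu-\mu^\sharp\|_1\le1-\|\mu^\sharp\|_1+2\|\mathcal E\|_1/R\le1-c .
\]
The explicit form of $J$ gives $\Delta(\mu^\sharp)\lesssim|z|/\ell$. So
$\Delta(\mu*\mu)\le(1-c)\Delta(\mu)+C|z|/\ell$. By \eqref{eq:evol}, the upper
derivatives satisfy
\begin{align*}
\Delta(\mu)^{\boldsymbol\cdot}&\le-(c-\delta)\Delta(\mu)+C|z|/\ell+2\delta,\\
\Delta(P)^{\boldsymbol\cdot}&\le-1.9\,\Delta(P)+2\Delta(\mu)+2(3-\beta).
\end{align*}
Integrate over a long fixed interval ending at $\sigma_n$, starting from the
bound $\Delta\le2$. We find that $\Delta(\mu)$ and $\Delta(P)$ are arbitrarily
small for large $n$, uniformly over sufficiently small $|z|/\ell_n$.

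View the four functions as step densities on $\mathbb R^d$, rescaled by $\ell_n$.
They are tight by Step 2. By the Kolmogorov--Riesz theorem, $\mu$ and $P$
converge in $L^1$. By Lemma~\ref{lem:Lp}(b) and \eqref{eq:L4}, they also converge
in $L^{4/3}$, while $P,Q,P^+$ converge weakly in $L^4$. Parseval's identity and
\eqref{eq:limits} now give
\begin{equation}\label{eq:pair}
\ell^d\langle P,\mu\rangle\to I_3,\qquad
\ell^d\langle P^+,\mu\rangle\to I_3+2I_4,\qquad
\ell^d\langle P,Q\rangle\to I_4 .
\end{equation}
In particular, $\delta/g\to I_3$, and so $g\to0$.

\smallskip
\emph{Step 4: double overlaps are negligible.}
Apply \eqref{eq:tree} between $\sigma_n-L$ and $\sigma_n$, with $L$ fixed. Then
$\Gamma$ has mass $e^L$, and $M_2$ grows by the factor $e^{3L+o(1)}$. By
\eqref{eq:R} and \eqref{eq:w}, $w\le\1_{\{0\}}+10e^L\mu$. Thus $T/M_2$ is at most
a constant times a mixture of translates of $\mu\otimes\mu$, plus a measure of
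mass $O(e^{-L})$. The constants do not depend on $L$ for large $n$.

Since $\|\mu\otimes\mu\|_{3/2}\lesssim\ell^{-2d/3}$, the function
$(T/M_2-\Lambda\ell^{-2d})_+$ has mass $\theta\lesssim e^{-L}+\Lambda^{-1/2}$. Its
first marginal $Q^\circ$ is at most $Q$, so
$\|Q^\circ\|_{4/3}\le\theta^{2/3}\|Q\|_4^{1/3}$. Insert this splitting into
\[
\E\sum_{x\in A}o_x^2=\sum_{y,y'}T(y,y')\,\E\sum_{x\in A}\1_{\{x+y,\,x+y'\in A\}}.
\]
Using \eqref{eq:L4}, we get
\[
\Omega\le\Lambda\ell^{-2d}m_3+N\langle P,Q^\circ\rangle
\lesssim\Lambda g^2+\theta^{2/3}g .
\]
Let $n\to\infty$, and then $L,\Lambda\to\infty$. This shows that $\Omega=o(g)$.
Finally, \eqref{eq:beta}, \eqref{eq:pair} and \eqref{eq:ratio} give
$(3-\beta)/g\to2I_3+6I_4=4I_3$.
\end{proof}

\begin{proposition}[Asymptotic overlap]\label{prop:flow}
If $\alpha=d/2$, then $\delta\sim I_3g\sim1/(3\sigma)$ as $\sigma\to\infty$. If
$\eps>0$ is sufficiently small, then $\mathrm W(\sigma)$ holds for every
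$\sigma$. The upper and lower limits of $\delta$ and of $I_3g$, as
$\sigma\to\infty$, then all equal $\eps/3+o(\eps)$ as $\eps\downarrow0$.
\end{proposition}

\begin{proof}
By the definitions of $g$ and $\beta$,
\[
\dot g/g=\beta-(1-\delta)-(2-\eps).
\]
Whenever Proposition~\ref{prop:loop} applies, it follows that
\begin{equation}\label{eq:flow}
|\dot g/g-\eps+3\delta|\le\kappa\delta,\qquad|\delta-I_3g|\le\kappa I_3g .
\end{equation}
At $\alpha=d/2$, it eventually applies for every $\kappa$, because $\delta\to0$.
Hence $(1/g)^{\boldsymbol\cdot}\to3I_3$, which gives the first assertion.

Fix $\kappa\le1/10$ and the corresponding $L,\delta_1$. We may decrease
$\delta_1$ so that $\delta_1<\min\{\delta_0,I_3g_0,1/100\}$. At $\alpha=d/2$,
choose $\sigma_1\ge\sigma_*+L$ such that $\delta\le\delta_1/4$ on
$[\sigma_1-L,\sigma_1]$. By Lemma~\ref{lem:cont}, for all small $\eps>0$, the
condition $\mathrm W(\sigma_1)$ holds and $\delta\le\delta_1/3$ on that interval.
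We may also assume $\eps\le\delta_1/2$.

As long as $\mathrm W(\sigma)$ and $\delta\le\delta_1$ persist, \eqref{eq:flow}
shows that $g$ decreases whenever $I_3g\ge\eps$. Thus $I_3g\le\delta_1/2$. This
gives the strict inequalities $g<g_0$, $\delta<\delta_1$ and
$\beta\ge3-5\delta>2.9$. By continuity, the hypotheses persist for all
$\sigma\ge\sigma_1$. We then have $\dot g/g=\eps-3(1+O(\kappa))I_3g$ on
$[\sigma_1,\infty)$. The limit points of $I_3g$ and of $\delta$ therefore lie in
$(1+O(\kappa))\eps/3$. As $\kappa$ was arbitrary, the proof is complete.
\end{proof}

\section{From the flow to the critical exponents}\label{sec:exponents}

It remains to pass from subcritical moments to the tails at $t_c$.

\begin{proposition}[Critical tails]\label{prop:tails}
For each $C_0$ there is $\delta_2>0$ with the following property. Suppose that,
for all large $\sigma$, we have $\delta\le\delta_2$, $\beta\ge2.9$, and
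$m_j\le C_0N^{j-1}$ for $j=3,4$. Then, as $\sigma\to\infty$,
\[
\PP(r(t_c)>N)\asymp\PP(\eta(t_c)>KN)\asymp R/N .
\]
\end{proposition}

\begin{proof}
The logarithms of $N$ and $KN$ grow at rates between $1.9$ and $4$, and the
logarithm of $R/N$ has bounded derivative. It therefore suffices to prove each
bound with its threshold multiplied by a constant. Below, $t$ is the level
corresponding to $\sigma$, and quantities without an argument are taken at $t$.

\smallskip
\emph{The range.}
By the Paley--Zygmund and Markov inequalities, the size-biased law gives mass at
least $c$ to $\{N/2\le r\le CN\}$, with $c,C$ depending only on $C_0$. Hence
$\PP(r(t_c)\ge N/2)\gtrsim R/N$. It also follows that
$\Psi(u,\zeta)=\E[1-e^{-\zeta r(u)}]$ satisfies
\[
a:=\Psi(t,1/N)\le(1-c_1)R/N,
\]
for some $c_1=c_1(C_0)>0$. Choose $\delta_2$ so small that
$(t_c-t)R\le1/(1-\delta_2)\le1+c_1/2$. Then $\zeta(u)=1/N-a(u-t)$ is at least
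$c_1/(2N)$ on $[t,t_c]$.

A graft adds at most its own size, so
$\partial_u\Psi\le\Psi\,\partial_\zeta\Psi$. Consequently $v(u)=\Psi(u,\zeta(u))$
satisfies $v'\le(v-a)\,\partial_\zeta\Psi$ and $v(t)=a$. Thus $v\le a$ on
$[t,t_c)$, and
\begin{equation}\label{eq:trunc}
\lim_{u\uparrow t_c}\E[r(u)\wedge N]\lesssim R .
\end{equation}
Since $R/N\to0$, the limit of $r(u)$ as $u\uparrow t_c$ is almost surely finite.
There are then finitely many marks below $t_c$, and almost surely none at $t_c$.
So both $r$ and $\eta$ are left-continuous at $t_c$, and \eqref{eq:trunc} gives
$\PP(r(t_c)>N)\lesssim R/N$.

\smallskip
\emph{The duration, upper bound.}
Keep $N$ fixed and let $F(u)=\E[\eta(u);\,r(u)\le N]$. The range can remain of
size at most $N$ only if the graft has size at most $N$. Hence
$F'\le\E[r(u)\wedge N]\,F$. By \eqref{eq:trunc} and \eqref{eq:R},
$F(t_c)\lesssim D$. Markov's inequality gives
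\[
\PP(\eta(t_c)>KN)\le\PP(r(t_c)>N)+CD/(KN)\lesssim R/N .
\]

\smallskip
\emph{The duration, lower bound.}
Put $U=\E[r\eta]$ and $H=\E\eta^2$. Compensation gives
\[
DN\le\dot U\le2U+DN,\qquad \dot H=H+2KU .
\]
To see that $U$ and $H$ are finite, derive the upper inequalities for
$\eta\wedge n$ first and let $n\to\infty$. The logarithms of $DN$ and $KDN$ grow
at rates between $2.9$ and $5$. Therefore $U\asymp DN$ and $H\lesssim KDN$. By
H\"older's inequality,
\[
U\le sR+H^{1/2}M_4^{1/4}\,\PP(\eta>s)^{1/4}.
\]
Take $s=cKN$ with $c$ so small that $sR\le U/2$. Since $M_4\lesssim RN^3$, we
obtain $\PP(\eta(t)>s)\gtrsim R/N$. Finally, $\eta(t_c)\ge\eta(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:flow}, the condition $\mathrm W(\sigma)$ holds for all
$\sigma$, and $g$ is bounded away from zero and infinity. This gives
\eqref{eq:hyper}. Lemmas~\ref{lem:fourier} and \ref{lem:Lp}(b) give tightness and
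absolute continuity. The constant $C_0$ supplied by \eqref{eq:mom} is uniform in
$\alpha$, so Proposition~\ref{prop:tails} applies for small $\eps$.

We have $\log N=(2-\eps)\sigma+O(1)$ and $\log K=\int_0^\sigma\delta+O(1)$. As
$\sigma\to\infty$, the limit points of
\[
\frac{\log R}\sigma,\qquad\frac{\log(N/R)}\sigma,\qquad\frac{\log(KN)}\sigma
\]
are therefore $1-\eps/3$, $1-2\eps/3$ and $2-2\eps/3$, respectively, up to
$o(\eps)$. By \eqref{eq:R} and Proposition~\ref{prop:tails}, again up to
$o(\eps)$,
\[
\gamma^\pm=\frac1{1-\eps/3},\qquad
\tau^\pm-1=\frac{1-2\eps/3}{2-2\eps/3},\qquad
\tau_r^\pm-1=\frac{1-2\eps/3}{2-\eps}.
\]
Expanding in $\eps$ gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dc}]
(i) By Proposition~\ref{prop:entry}, both $\delta$ and $3-\beta$ are integrable.
Thus $R\asymp D$ and $N\asymp D^2$. Apply \eqref{eq:R} and
Proposition~\ref{prop:tails}.

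(ii) Proposition~\ref{prop:flow} gives $K=\sigma^{1/3+o(1)}$ and
$N\asymp D^2/\sigma$. Hence $R/N=\sigma^{2/3+o(1)}/D$ and
$KN=D^2\sigma^{-2/3+o(1)}$. Apply \eqref{eq:R} and Proposition~\ref{prop:tails}
again.

(iii) By \eqref{eq:evol} and \eqref{eq:chi}, the logarithm of
$\langle\chi_k,G\rangle$ grows at rate at most two. So
$\langle\chi_k,G\rangle\lesssim D^2|k|^\alpha$. Since $N\lesssim D^2$, the
quantity $F=M_2\langle\chi_k,Q\rangle$ satisfies
\[
\dot F\le3F+2N\langle\chi_k,G\rangle\le3F+CD^4|k|^\alpha .
\]
Thus $F\lesssim D^4|k|^\alpha$. Averaging over $|k|\le1/n$ gives
$M_2\,Q(|y|>n)\lesssim D^4n^{-\alpha}$ for $n\ge1$. On the other hand,
$M_2\,Q(|y|\le n)\lesssim n^dR$. Together with Lemma~\ref{lem:entropy}, this
yields
\[
R^4/D\lesssim n^dR+D^4n^{-\alpha}.
\]
Take $n^d=cR^3/D$ with $c$ small. If this makes $n<1$, then $D\gtrsim R^3$.
Otherwise $R^{4d+3\alpha}\lesssim D^{5d+\alpha}$. In both cases
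$D\gtrsim R^{(4d+3\alpha)/(5d+\alpha)}$, and \eqref{eq:R} finishes the proof.
\end{proof}

\end{document}
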